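\documentclass{sig-alternate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\def \QQ {{\cal Q}}
\def \RR {{\cal R}}
\def \AA {{\cal A}}
\def \DD {{\cal D}}
\def \Exp {{\bf E}}

\begin{document}

\title{Online Survivable Network Design with Exact Connectivity
and a Subpolynomial Ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study online survivable network design in general graphs. Pairs
of vertices arrive one at a time, each with its own requirement, and
the algorithm must buy edges that give the pair the required number
of edge-disjoint paths. The best known competitive ratio, due to
Gupta, Krishnaswamy and Ravi, is $O(k\log^3 n)$, where $k$ is the
largest requirement and $n$ is the number of vertices. Whether the
factor $k$ is necessary has been open since 2009. Later algorithms
that avoid it in general graphs supply only a fraction of the
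requested paths.

We show that neither the factor $k$ nor any fixed power of it is
necessary for a subpolynomial ratio. We give a
$2^{O(\sqrt{\log m\log\log m})}$-competitive randomized algorithm,
where $m$ is the number of edges. It handles arbitrary pairs with
arbitrary requirements and meets every requirement in full. On simple
graphs the ratio is $n^{o(1)}$ for all $k$. The algorithm does not
run in polynomial time, and the existence of a polylogarithmic ratio
remains open.

The algorithm is driven by the weight augmentation method that Alon,
Azar and Gutner used for online set cover with repetitions. The
fractional solution is rounded by means of a two-stage theorem, whose
loss is polylogarithmic and independent of $k$.
\end{abstract}

\section{Introduction}\label{sec:intro}

A network that has to survive edge failures must join its clients by
several edge-disjoint paths. We consider the setting in which the
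clients appear over time and a purchased edge cannot be returned.

This is a covering problem with repetitions. The edges play the role
of sets, and a cut that separates a pair with requirement $r$ is an
element that must be covered by $r$ different sets. For online set
cover, Alon, Azar and Gutner \cite{AAG05} showed that repetitions are
essentially free: their ratio does not depend on how often an element
is requested. In network design the elements are exponentially many,
and the best known ratio is linear in the number of repetitions. The
subject of this paper is the removal of this dependence.

\textbf{The online survivable network design problem.} An instance
has two parts:
\begin{itemize}
\item An undirected multigraph $G=(V,E)$ with $n$ vertices and $m$
edges, known in advance. An edge $e$ has a cost $c_e\ge0$ and can be
bought only once.
\item A sequence of requests $\rho=(s,t,r)$, where $s\ne t$ are
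vertices joined by at least $r$ edge-disjoint paths in $G$. The
largest requirement $r$ is denoted by $k$.
\end{itemize}
A set of edges {\em serves} $\rho$ if it contains $r$ edge-disjoint
paths from $s$ to $t$. After each arrival, the edges bought so far
must serve all the requests seen so far. A randomized algorithm is
$\gamma$-competitive if, on every sequence fixed in advance, its
expected cost is at most $\gamma$ times the cost of the cheapest edge
set that serves the sequence.

\textbf{Previous results for survivable network design.} The offline
problem has a $2$-approximation, due to Jain \cite{J01}. For $k=1$ the
online problem is Steiner forest, whose competitive ratio is
$\Theta(\log n)$ \cite{IW91,BC97}. Gupta, Krishnaswamy and Ravi
\cite{GKR12} gave a randomized $O(k\log^3 n)$-competitive algorithm
for the general problem. The case $k=2$ was improved in \cite{NUW22}.

Dehghani et al.\ \cite{DEHLS18} single out the linear dependence on
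$k$ as an important open problem, and ask whether it can be made
logarithmic. They obtain polylogarithmic ratios while supplying about
half of the required paths. Recently, Hajiaghayi and Seddighin
\cite{HS26} obtained the ratio $O(\epsilon^{-1}\log n\log^2 m)$ while
supplying a $1/(1+\epsilon)$ fraction of the paths. For exact
connectivity their bounds are still at least linear in $k$, and they
ask whether a polylogarithmic ratio is possible. Thus, for
$k=n^{\Omega(1)}$, all these results leave the ratio for exact
connectivity polynomial in $n$.

\textbf{Previous results for connectivity augmentation.} Suppose that
a $k$-edge-connected spanning graph is given for free, and every
request asks for $k+1$ paths. Here ratios independent of $k$ are known
\cite{GS26}, and the optimal one is $\Theta(\log n)$ \cite{GHL26}. In
the general problem there is no such fixed graph, and the requirements
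may all be different. For the vertex-connectivity version of
augmentation, Long, Mahabadi and Tarnawski \cite{LMT26} prove a lower
bound of $2^{\Omega(\sqrt{\log n})}$ when $k$ is unrestricted.

\textbf{Our results.} We give a randomized algorithm for online
survivable network design whose competitive ratio is
$$2^{O(\sqrt{\log m\log\log m})}.$$
It places no restriction on the pairs, the requirements, the costs or
the order of arrival, and it loses no connectivity. To our knowledge
this is the first subpolynomial ratio for the general problem. In
particular, it rules out any lower bound of the form $k^{\Omega(1)}$
that holds for $k=m^{\Omega(1)}$. It improves on \cite{GKR12} whenever
$k\ge2^{C\sqrt{\log m\log\log m}}$, for a suitable constant $C$.

The result has two limitations. It does not reach the polylogarithmic
ratio asked for in \cite{DEHLS18,HS26}, and for small $k$ the bound of
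\cite{GKR12} remains better. Also, the algorithm solves an exponentially
large zero-sum game, so our theorem concerns the competitive ratio and
not the running time.

The main ingredient is a two-stage theorem with polylogarithmic loss.
Consider a family of request sets, any $M$ of which can be served
together at cost $J$. We show that a random edge set of expected cost
$O(J\log^9m)$ reduces the expected remaining cost of each member of the
family to $O((J/M)\log^9m)$.

\textbf{Techniques.} We start from the key idea of \cite{AAG05}, which
builds on \cite{AAABN06}. A monotone fractional solution is maintained
by multiplicative augmentations, and the step size is inversely
proportional to the remaining deficit. This makes its cost independent
of the number of repetitions. The rounding in \cite{AAG05} needs a
union bound over the elements, which we cannot afford. Instead, we use
the cost of the fractional solution as a clock. While the clock
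advances only a little, all possible continuations of the input can
share the current fractional solution. The two-stage theorem then
prepares for all of them, and leaves a much cheaper instance that we
solve recursively.

To prove the two-stage theorem, we add to the capacity of each cut a
term logarithmic in its number of vertices. The nearly violated cuts
then correspond to polynomially many points arranged on lines, and a
cheap solution covers these points in intervals. Hence a solution for
randomly sampled requests also covers most points of a fresh sample.

Several other ideas are borrowed. Buying a solution for sampled
scenarios is the boosted sampling of \cite{GPRS04}, and it was used for
survivable networks, with a loss depending on $k$, in \cite{GKR12}.
The comparison of two samples is the symmetrization of \cite{VC71}.
Working from large deficits down to small ones follows
\cite{GGPSTW94}. Our grouping of cuts resembles the halo families of
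\cite{N12}, and our lines are an approximate analogue of the structure
of minimum cuts in \cite{DV94}. Cut trees with an artificial root
appear in \cite{FTT04}. Lemma \ref{split} combines isolating cuts and
binary labels, as in \cite{LP20}, with the congestion-two routing to
other terminals used in \cite{CK08}. The minimax theorem was recently
used to design fractional online algorithms in \cite{KMPS26}.

\section{Fractional algorithm for \\ network design}\label{sec:frac}

The following notation is used throughout the paper.
\begin{itemize}
\item $\delta(S)$ is the set of edges with exactly one end in
$S\subseteq V$, and $d_Y(S)=|\delta(S)\cap Y|$ for $Y\subseteq E$.
\item $S$ {\em separates} $\rho=(s,t,r)$ if it contains exactly one of
$s,t$. By Menger's theorem, $Y$ serves $\rho$ if and only if
$d_Y(S)\ge r$ for all such $S$. A vector $x\in[0,1]^E$ serves $\rho$ if
$x(\delta(S))\ge r$ for all such $S$.
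\item $OPT(Q\mid H)$ is the least cost of a set $Y$ such that $H\cup Y$
serves all the requests in $Q$.
\end{itemize}
After deleting isolated vertices and increasing $m$ by a constant
factor, we may regard $m$ as a sufficiently large upper bound on both
$|V|$ and $|E|$. Logarithms written $\log$ have base $2$. Until Theorem
\ref{main}, all costs are integers in $\{0,1,\ldots,m\}$.

The algorithm of this section is that of \cite{AAG05}, with cuts in the
role of elements. It keeps a weight $w_e$ for each edge. Initially
$w_e=1$ if $c_e=0$, and $w_e=1/m^2$ otherwise. The fractional solution
is $x_e=\min\{w_e,1\}$. When $\rho=(s,t,r)$ arrives, the following {\em
weight augmentation} is repeated until $x$ serves $\rho$.
\begin{enumerate}
\item Find a set $S$ that separates $\rho$ and has $x(\delta(S))<r$.
\item Let $F=\{e\in\delta(S):w_e<1\}$ and $q=r-|\delta(S)\setminus F|$.
\item For each $e\in F$, set $w_e\gets w_e(1+\frac1{qc_e})$.
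\end{enumerate}
Note that $q>x(F)\ge0$, and that $c_e\ge1$ for $e\in F$. Put
$L=2+2\log m$.

\begin{lemma}\label{frac}
If the requests can be served at cost at most $\alpha$, where
$\alpha\ge1$, then $c\cdot x\le L\alpha$ at all times.
\end{lemma}

\begin{proof}
Let $Y^*$ be an optimal solution, and consider
$\Phi=\prod_{e\in Y^*}w_e^{c_e}$. Initially $\Phi\ge m^{-2\alpha}$. No
weight exceeds $2$, so always $\Phi\le2^\alpha$. In an augmentation,
$Y^*$ has at least $q$ edges in $F$. Each of them multiplies $\Phi$ by
$(1+\frac1{qc_e})^{c_e}\ge1+\frac1q$, so $\Phi$ at least doubles. There
are therefore at most $\alpha(1+2\log m)$ augmentations. Each one raises
$c\cdot x$ by at most $x(F)/q<1$, and initially $c\cdot x\le1$.
\end{proof}

\section{Reducing network design to covering points on lines}
\label{sec:lines}

For reals $0<a\le b$, call an edge set $Y$ {\em $(a,b)$-feasible} for a
set of requests $Q$ if
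$$d_Y(S)+a\ln|S|\ge r-b$$
for every $(s,t,r)\in Q$ and every $S$ that separates it. We show that
decreasing $b$ by a constant fraction of $a$ is a covering problem with
few elements. The constants are
$$\eta=10^{-6},\qquad \epsilon=\eta^2/100.$$

Fix $a$, $b$, a set of requests $\RR$, and an edge set $B$ that is
$(a,b)$-feasible for $\RR$. In this section a set of requests is
understood to contain, with each $\rho=(s,t,r)$, its reversal
$\bar\rho=(t,s,r)$. A second request is written $\rho'=(s',t',r')$. A
{\em $\rho$-cut} is a set that contains $s$ but not $t$. Define
$$\phi(S)=\frac{d_B(S)}a,\quad \phi_Y(S)=\frac{d_{Y\setminus B}(S)}a,
\quad \ell_\rho=\frac{r-b}a .$$
If $S$ separates $\rho\in\RR$, then its {\em slack}
$$\sigma_\rho(S)=\phi(S)+\ln|S|-\ell_\rho$$
is nonnegative. Every cut function $d$ is submodular and posimodular:
\begin{eqnarray*}
d(S)+d(S')&\ge& d(S\cap S')+d(S\cup S'),\\
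d(S)+d(S')&\ge& d(S\setminus S')+d(S'\setminus S).
\end{eqnarray*}

\begin{lemma}\label{uncross}
Let $S$ be a $\rho$-cut and $S'$ a $\rho'$-cut, and let
$\tau=\sigma_\rho(S)+\sigma_{\rho'}(S')$. Then at least one of the
following holds:
\begin{eqnarray}
|S\cap S'|\,|S\cup S'|&\ge& e^{-\tau}|S|\,|S'|,\label{sub}\\
|S\setminus S'|\,|S'\setminus S|&\ge& e^{-\tau}|S|\,|S'|.\label{posi}
\end{eqnarray}
If $s\in S'$ and $t'\notin S$, then (\ref{sub}) holds.
\end{lemma}

\begin{proof}
Let $f(X)$ be the largest of $\ell_\rho,\ell_{\rho'}$ over those of the
two requests that $X$ separates, and $-\infty$ if it separates neither.
Then $\phi(X)+\ln|X|\ge f(X)$ whenever $f(X)$ is finite. By
submodularity, (\ref{sub}) follows if
$f(S\cap S')+f(S\cup S')\ge\ell_\rho+\ell_{\rho'}$. By posimodularity,
(\ref{posi}) follows if
$f(S\setminus S')+f(S'\setminus S)\ge\ell_\rho+\ell_{\rho'}$.

The function $f$ is symmetric, and $f(X\cup X')\le\max\{f(X),f(X')\}$
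for disjoint $X,X'$. Consider the four parts into which $S$ and $S'$
divide $V$, and take one on which $f$ is smallest. Of the two parts
adjacent to it, one has value at least $f(S)$ and the other has value
at least $f(S')$. These two parts are diagonally opposite, so one of the
two conditions holds.

Finally, if $s\in S'$ and $t'\notin S$, then $S\cap S'$ is a $\rho$-cut
and $S\cup S'$ is a $\rho'$-cut, so the first condition holds.
\end{proof}

\textbf{Centers.} A $\rho$-cut with $\rho\in\RR$ is {\em tight} if its
slack is less than $\epsilon$. Divide the tight cuts into $O(\log m)$
{\em classes}, according to the power $N$ of $1+\epsilon$ for which
$N\le|S|<(1+\epsilon)N$. In each class choose a maximal family of tight
cuts, any two of which share at most $N/10$ vertices. The chosen sets
are the {\em centers}. For a center $A$ define
\begin{eqnarray*}
\omega_A(S)&=&(|S\cap A|+2|S\setminus A|)/|A|,\\
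g_A(S)&=&\phi(S)+\omega_A(S),\\
\ell^A_\rho&=&\ell_\rho+1-\ln|A|,\\
\psi_A(S)&=&y-1-\ln y+|S\setminus A|/|A|,
\end{eqnarray*}
where $y=|S|/|A|$. Then $\psi_A(S)\ge0$. For every $S$ that separates
$\rho$ we have
\begin{equation}\label{excess}
g_A(S)-\ell^A_\rho=\sigma_\rho(S)+\psi_A(S).
\end{equation}
An {\em $A$-cut for $\rho$} is a $\rho$-cut $S$ with
$g_A(S)\le\ell^A_\rho+10\eta$. An {\em $A$-cut} is an $A$-cut for some
request in $\RR$. Since $\psi_A(A)=0$, the center $A$ is itself an
$A$-cut.

\begin{lemma}\label{close}
(a) For each tight cut $S$ there is a center $A$ with
$\psi_A(S)\le\eta/2$.

(b) Every $A$-cut $S$ for $\rho$ has $\sigma_\rho(S)\le10\eta$ and
$|S\triangle A|\le|A|/100$.
\end{lemma}

\begin{proof}
(a) By maximality, some center $A$ in the class of $S$ has
$|S\cap A|>N/10$. Apply Lemma \ref{uncross} to $S$ and $A$, with
$\tau<2\epsilon$. Inequality (\ref{posi}) would give
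$|S\cap A|\le2\epsilon|S|$, so (\ref{sub}) holds. Hence
$$|S\setminus A|\,|A\setminus S|=|S||A|-|S\cap A||S\cup A|
\le2\epsilon|S||A|,$$
and therefore
$$|S\triangle A|^2=(|S|-|A|)^2+4|S\setminus A||A\setminus S|
\le9\epsilon|A|^2 .$$
Thus $|S\triangle A|\le0.3\eta|A|$. Since $y-1-\ln y\le(y-1)^2$ for
$|y-1|\le1/2$, we get $\psi_A(S)\le\eta/2$.

(b) By (\ref{excess}), both $\sigma_\rho(S)$ and $\psi_A(S)$ are at most
$10\eta$. For $y\le1$ we have $y-1-\ln y\ge(1-y)^2/2$. Hence
$$\frac{|S\triangle A|}{|A|}=\frac{2|S\setminus A|}{|A|}+1-y
\le20\eta+\sqrt{20\eta}<\frac1{100}.$$
\end{proof}

\begin{lemma}\label{two}
Suppose that $\rho=(s,t,r)$ has an $A$-cut. Then there is at most one
other center $A'$ in the class of $A$ such that $s$ lies in an $A'$-cut.
\end{lemma}

\begin{proof}
Say that $X$ is {\em near} a center $A$ if $|X\triangle A|\le|A|/50$. If
$X$ and $X'$ are near different centers of the class, then
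$|X\cap X'|\le0.15N$, $|X\cup X'|\le2.05N$ and $|X|,|X'|\ge0.98N$. So
(\ref{sub}) fails for $\tau\le40\eta$, and Lemma \ref{uncross} gives the
following rule.

\smallskip\noindent
$(*)$ If a $\rho$-cut $X$ and a $\rho'$-cut $X'$ are near different
centers of the class and have slacks at most $20\eta$, then
$s\notin X'$ or $t'\in X$. In particular, $\rho\ne\rho'$.
\smallskip

Let $S$ be an $A$-cut for $\rho$. Let $S'$ be an $A'$-cut for $\rho'$
with $A'\ne A$ and $s\in S'$. By $(*)$ we have $t'\in S$.

We claim that $t\in S'$. If not, then $(*)$ with the roles exchanged
gives $s'\notin S$. Then $S$ separates $\rho'$, so
$\ell_{\rho'}\le\phi(S)+\ln|S|\le\ell_\rho+10\eta$. It follows that $S'$
is a $\rho$-cut of slack at most $20\eta$, which contradicts $(*)$.

Therefore $S'\setminus S$ is a $\bar\rho$-cut, and $S\setminus S'$
separates $\rho'$. By posimodularity,
$$\sigma_\rho(S'\setminus S)+\sigma_{\rho'}(S\setminus S')\le20\eta+
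\ln\frac{|S'\setminus S||S\setminus S'|}{|S'||S|}.$$
Thus $S'\setminus S$ has slack at most $20\eta$ and size at least
$e^{-20\eta}|S'|$, so it is near $A'$. Two different choices of $A'$
would give two such $\bar\rho$-cuts, contradicting $(*)$.
\end{proof}

Each center $A$ is an $A$-cut, so Lemma \ref{two} shows that a class has
at most $2m$ centers. Next we divide a solution among the centers.

We use the theorem of Lov\'asz and Cherkassky \cite{L76,C77} in its
fractional form. In a graph with unit capacities and a set of terminals,
there is a fractional packing of paths between distinct terminals with
the following property. For every terminal, the weight of the paths
ending at it equals the size of a minimum cut between it and the other
terminals.

\begin{lemma}\label{split}
If $R$ serves $Q\subseteq\RR$, then there are sets $R_A\subseteq R$, one
for each center, with $\sum_Ac(R_A)=O(\log^2m)\,c(R)$, such that
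$d_{B\cup R_A}(S)\ge r$ whenever $S$ is an $A$-cut for a request
$(s,t,r)\in Q$.
\end{lemma}

\begin{proof}
Label the centers of each class by distinct binary strings of length
$\lceil\log 2m\rceil$. A class, a coordinate and a bit determine a family
$\AA$, consisting of the centers of the class with that bit in that
coordinate. There are $O(\log^2m)$ families.

Fix a family $\AA$. For $A\in\AA$, let $T_A$ consist of the vertices that
lie in some $A$-cut but in no $A'$-cut with $A'\in\AA\setminus\{A\}$. The
sets $T_A$ are disjoint, and every $A$-cut avoids $T_{A'}$ for $A'\ne A$.
We ignore the centers with $T_A=\emptyset$.

Let $\Gamma=B\cup R$. Among the sets that contain $T_A$ and avoid all the
other $T_{A'}$, let $W_A$ be an inclusion-minimal minimizer of
$d_\Gamma$. By posimodularity the sets $W_A$ are disjoint.

Contract each $T_A$ to a terminal and take the packing above in
$\Gamma$. The paths ending at $T_A$ form a flow of value $d_\Gamma(W_A)$
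from $T_A$ to the other terminals. Charge only for the edges of
$R\setminus B$. Each path belongs to two flows, so all the flows together
cost at most $2c(R)$. By integrality of minimum cost flows, we may replace
each flow by $d_\Gamma(W_A)$ edge-disjoint paths without raising its
cost. Let $R_A^\AA$ consist of the edges of $R\setminus B$ that lie on
these paths or have an end in $W_A$. Then $\sum_Ac(R^\AA_A)\le4c(R)$.

Let $S$ be an $A$-cut for $(s,t,r)\in Q$ with $s\in T_A$, and put
$\Gamma'=B\cup R_A^\AA$. All the paths of $A$ cross $S\cup W_A$, so
$d_{\Gamma'}(S\cup W_A)\ge d_\Gamma(W_A)=d_{\Gamma'}(W_A)$. By
submodularity,
$$d_{\Gamma'}(S)\ge d_{\Gamma'}(S\cap W_A)=d_\Gamma(S\cap W_A)\ge r,$$
where the last step holds since $S\cap W_A$ contains $s$ and not $t$.

By Lemma \ref{two}, whenever $(s,t,r)$ has an $A$-cut there is a family
$\AA$ containing $A$ for which $s\in T_A$. So we may take
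$R_A=\bigcup_\AA R_A^\AA$.
\end{proof}

\textbf{Lines.} Fix a center $A$, and write $g,\omega$ for
$g_A,\omega_A$. Give the edges of $B$ capacity $1/a$. Add a root $o$,
joined to each $v\in V$ by an edge of capacity $\omega(\{v\})$. The
capacity of a cut $S\subseteq V$ is now $g(S)$.

Take a Gomory--Hu cut tree of this graph \cite{GH61}. This is a tree on
$V\cup\{o\}$ with the following property. For each tree edge $f$, let
$C_f\subseteq V$ be the side of $f$ that avoids $o$. Then $C_f$ minimizes
$g$ among the sets that separate the ends of $f$.

Call $f$ {\em critical} if $C_f$ is an $A$-cut. If $f$ lies on the tree
path from $s$ to $t$, then $C_f$ is a $\rho$-cut or a $\bar\rho$-cut. This
gives a second rule.

\smallskip\noindent
$(**)$ If a set $X$ with $g(X)\le\ell^A_\rho+10\eta$ separates the ends of
an edge $f$ on the tree path from $s$ to $t$, then $f$ is critical.
\smallskip

Taking $X=A$ shows that a critical edge exists. By Lemma \ref{close}(b),
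any two $A$-cuts intersect, so the sets $C_f$ of the critical edges are
nested. Hence there is a tree path $v_0,v_1,\ldots,v_p$, directed towards
the root, which contains all the critical edges and begins with one. Write
$f_j=v_{j-1}v_j$, $C_j=C_{f_j}$ and $\lambda_j=g(C_j)$.

The {\em line} of $A$ consists of the {\em points} $1,\ldots,p$, in this
order. A set $X\subseteq V$ has {\em type $j$} if
$$X\cap\{v_0,\ldots,v_p\}=\{v_0,\ldots,v_{j-1}\}.$$
Every such set has $g(X)\ge\lambda_j$. We make two definitions.
\begin{itemize}
\item A request $\rho$ {\em needs} the point $j$ if some $\rho$-cut $S$ of
type $j$ has $g(S)\le\ell^A_\rho+\eta$.
\item An edge set $Y$ {\em covers} the point $j$ if
$g(X)+\phi_Y(X)\ge\lambda_j+\eta$ for every $X$ of type $j$.
\end{itemize}

\begin{lemma}\label{types}
(a) Every $\rho$-cut $S$ with $g(S)\le\ell^A_\rho+\eta$ has a type.

(b) If $\rho$ needs $j$, then
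$\ell^A_\rho\le\lambda_j\le\ell^A_\rho+\eta$, and every set $X$ of type
$j$ with $g(X)\le\lambda_j+9\eta$ is an $A$-cut for $\rho$.
\end{lemma}

\begin{proof}
(a) The set $S$ separates the ends of some edge on the tree path from $s$
to $t$. By $(**)$ this edge is some $f_j$. Since $C_j$ separates $\rho$,
(\ref{excess}) gives
\begin{equation}\label{sandwich}
\ell^A_\rho\le\lambda_j\le g(S)\le\ell^A_\rho+\eta.
\end{equation}
For every $i$ we have $C_i\supseteq C_1$, and both $C_1$ and $S$ are
$A$-cuts. So $\omega(S\cap C_i)\ge0.98$, and by posimodularity of $\phi$,
\begin{eqnarray*}
g(S\setminus C_i)+g(C_i\setminus S)&\le&g(S)+\lambda_i-2\omega(S\cap C_i)\\
&<&\lambda_j+\lambda_i .
\end{eqnarray*}
It is therefore impossible that one of $S\setminus C_i$ and
$C_i\setminus S$ separates the ends of $f_j$ while the other separates
the ends of $f_i$. We apply this three times.
\begin{itemize}
\item Let $i=j$. If $v_j\in S$ and $v_{j-1}\notin S$, then both
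differences separate the ends of $f_j$. Hence $v_{j-1}\in S$ and
$v_j\notin S$.
\item Let $i>j$. Then $C_i\setminus S$ separates the ends of $f_j$. If
$v_i\in S$, then $S\setminus C_i$ separates those of $f_i$. Hence
$v_i\notin S$.
\item Let $i<j$. Then $S\setminus C_i$ separates the ends of $f_j$. If
$v_{i-1}\notin S$, then $C_i\setminus S$ separates those of $f_i$. Hence
$v_{i-1}\in S$.
\end{itemize}
Thus $S$ has type $j$.

(b) Let $S$ be a $\rho$-cut witnessing that $\rho$ needs $j$. By the proof
of (a), $f_j$ lies on the tree path from $s$ to $t$, and (\ref{sandwich})
holds. Hence $g(X)\le\ell^A_\rho+10\eta$. By $(**)$, $f_j$ is the only
edge of this path whose ends are separated by $X$, and the same is true
for $S$. The two sets agree on the ends of $f_j$, so they agree along the
whole path. In particular $s\in X$ and $t\notin X$.
\end{proof}

There is one line for each center. Each line has at most $m$ points, and
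the total number of points is $O(m^2\log m)\le m^3$. Let $P(Q)$ be the set
of points, on all the lines, needed by the requests of $Q$. An {\em
interval} is a set of consecutive points on one line. If $Y$ covers a
point, then so does every superset of $Y$.

\begin{theorem}\label{structure}
Let $Q\subseteq\RR$.

(a) If $Y$ covers all the points of $P(Q)$, then $B\cup Y$ satisfies the
inequalities of $(a,b-\epsilon a)$-feasibility for $Q$.

(b) Suppose that $R$ serves $Q$. Then there are disjoint intervals $I$,
whose union contains $P(Q)$, and edge sets $Y_I$, such that $R$ covers
every point of every $I$, the set $Y_I$ covers $P(Q)\cap I$, and
$$\sum_Ic(Y_I)=O(\log^2m)\,c(R).$$
\end{theorem}

\begin{proof}
(a) We must show that $\sigma_\rho(S)+\phi_Y(S)\ge\epsilon$ for every
$\rho\in Q$ and every $\rho$-cut $S$. We may assume that
$\sigma_\rho(S)<\epsilon$. Take the center $A$ of Lemma \ref{close}(a).
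By (\ref{excess}), $g_A(S)\le\ell^A_\rho+\eta$. So $S$ has a type $j$, and
$\rho$ needs $j$. Using (\ref{excess}) again,
$$\sigma_\rho(S)+\phi_Y(S)\ge\lambda_j+\eta-\ell^A_\rho-\psi_A(S)
\ge\eta/2\ge\epsilon .$$

(b) Take the sets $R_A$ of Lemma \ref{split}. Fix a center $A$, and let
$\hat g=g+\phi_{R_A}$. We first show that if $\rho\in Q$ needs $j$, then
\begin{equation}\label{margin}
\hat g(X)\ge\lambda_j+9\eta\quad\mbox{for all $X$ of type $j$.}
\end{equation}
This is clear if $g(X)>\lambda_j+9\eta$. Otherwise $X$ is an $A$-cut for
$\rho$, by Lemma \ref{types}(b), and so $d_{B\cup R_A}(X)\ge r$. This
gives $\sigma_\rho(X)+\phi_{R_A}(X)\ge b/a\ge1$. By (\ref{excess}),
$\hat g(X)\ge\ell^A_\rho+1\ge\lambda_j+1-\eta$, which proves
(\ref{margin}).

Call a point of the line {\em open} if $R_A$ does not cover it. The
intervals $I$ are the maximal intervals without open points. They are
covered by $R$, and by (\ref{margin}) they contain all the points of
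$P(Q)$ on this line.

For an open point $i$, let $X_i$ be an inclusion-minimal minimizer of
$\hat g$ among the sets of type $i$. Then $\hat g(X_i)<\lambda_i+\eta$ and
$g(X_i)\ge\lambda_i$, so
$$g(X_i)<\lambda_i+\eta,\qquad\phi_{R_A}(X_i)<\eta .$$
If $i<i'$ are open, then $X_i\cap X_{i'}$ has type $i$ and
$X_i\cup X_{i'}$ has type $i'$. Submodularity and minimality imply that
$X_i\subseteq X_{i'}$.

Let $I$ lie between the consecutive open points $i<i'$. If one of them is
missing, use $X_i=\emptyset$ or $X_{i'}=V$, respectively. Let $Y_I$ be the
set of edges of $R_A$ with both ends in $X_{i'}\setminus X_i$. These sets
are disjoint for different intervals of the line, which gives the bound on
the total cost.

It remains to show that $Y_I$ covers each $j\in P(Q)\cap I$. Let $X$ have
type $j$, and put $X^*=(X\cap X_{i'})\cup X_i$, which also has type $j$.
Since $X\cup X_{i'}$ has type $i'$, submodularity gives
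$$g(X\cap X_{i'})\le g(X)+g(X_{i'})-\lambda_{i'}\le g(X)+\eta .$$
Since $X\cap X_i$ has type $i$, the same argument gives
$g(X^*)\le g(X)+2\eta$. (A step involving a missing point is vacuous.) An
edge of $R_A$ that crosses $X^*$ either crosses $X_i$ or $X_{i'}$, or else
it belongs to $Y_I$ and crosses $X$. By (\ref{margin}),
$$\lambda_j+9\eta\le\hat g(X^*)\le g(X)+\phi_{Y_I}(X)+4\eta .$$
Hence $Y_I$ covers $j$.
\end{proof}

\section{Sampling algorithm for \\ the two-stage problem}
\label{sec:sample}

Let $M\le m$ be a positive integer, let $J\ge1$, and put $\mu=J/M$. Let
$\QQ$ be a family of request sets, called {\em scenarios}. We assume that
any $M$ scenarios, not necessarily distinct, can be served together at
cost at most $J$. Fix a distribution $\DD$ on $\QQ$.

We build a {\em common} edge set $H$ and, for every scenario $Q$, a {\em
private} edge set $Z(Q)$. Suppose that $H\cup Z(Q)$ is $(a,b)$-feasible
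for $Q$, for every $Q\in\QQ$. We describe a {\em step} that replaces $b$
by $b-\epsilon a$. Let $U=\lceil6\log m\rceil$, and define the prices
$\pi_u=2^u\mu/m^3$.

The step uses an array of scenarios $Q_{u,i}$, with rows $0\le u\le U$ and
columns $1\le i\le M$. The entry $Q_{0,1}$ is reserved for the scenario
whose private set is being defined. All the other entries are drawn
independently from $\DD$, once for the whole step.
\begin{enumerate}
\item For $1\le u\le U$, let $R_u$ be a cheapest set that serves all the
scenarios in row $u$.
\item Let $H'$ be the union of $H$, the sets $R_u$, and the sets
$Z(Q_{u,i})$ with $(u,i)\ne(0,1)$.
\item Given $Q_{0,1}$, let $B=H\cup\bigcup_{u,i}Z(Q_{u,i})$ and
$\RR=\bigcup_{u,i}Q_{u,i}$, where both unions include the entry $(0,1)$.
Construct the lines of Section \ref{sec:lines} for $B$ and $\RR$.
\item For each scenario $Q$ in the array, let $P_0(Q)=P(Q)$, and perform
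the following for $u=1,\ldots,U$, starting from $P_{u-1}(Q)$.
\begin{enumerate}
\item While some edge set $Y$ covers $q\ge1$ of the remaining points and
has $c(Y)\le q\pi_u$, select $Y$ and remove those points. Let $P'_u(Q)$ be
the set of points left.\label{greedy}
\item Remove the points covered by $R_u$. Let $P_u(Q)$ be the set of points
left.
\end{enumerate}
\item Let $Z'(Q_{0,1})$ be the union of $Z(Q_{0,1})$ and the sets selected
for $Q_{0,1}$.
\end{enumerate}
All choices are made by fixed rules. In particular, the lines depend only
on $B$ and $\RR$, and the choices in step \ref{greedy} depend only on the
lines, the price and the remaining points. Note that $H'$ does not depend
on $Q_{0,1}$. Letting $Q_{0,1}$ range over $\QQ$ defines $Z'$ on all of
$\QQ$.

For the analysis, $Q_{0,1}$ is also drawn independently from $\DD$. Let
$n_u=\Exp|P_u(Q_{0,1})|$.

\begin{lemma}\label{decay}
For $1\le u\le U$,
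$$n_u\le n_{u-1}/4+O(\log^3m)\,\mu/\pi_u .$$
\end{lemma}

\begin{proof}
Condition on all the rows other than $0$ and $u$, and on the unordered
pairs $\{Q_{0,i},Q_{u,i}\}$ for $1\le i\le M$. This fixes $B$, $\RR$, the
lines and $R_1,\ldots,R_{u-1}$. It therefore fixes the set $P'_u(Q)$ for
every scenario $Q$ in the array. What remains random is one fair coin for
each column, which decides the member of the pair that goes to row $u$.

For an interval $I$ and an integer $1\le q\le m$, define
$$z_v=\sum_{i=1}^M\min\{q,|P'_u(Q_{v,i})\cap I|\},\qquad v\in\{0,u\}.$$
The sum $z=z_0+z_u$ is fixed. The difference $z_u-z_0$ is a sum of fixed
numbers with independent random signs, and the squares of these numbers add
up to at most $qz$. By Hoeffding's inequality, it exceeds $\theta>0$ with
probability at most $e^{-\theta^2/(2qz)}$ (if $z=0$, it vanishes). Take
$\theta=z/8+60q\ln m$, so that $\theta^2\ge30qz\ln m$. There are at most
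$m^5$ pairs $(I,q)$. Hence, with probability at least $1-m^{-10}$, all of
them satisfy
\begin{equation}\label{conc}
z_0\ge{\textstyle\frac79}z_u-54q\ln m .
\end{equation}

Suppose that this event occurs. Apply Theorem \ref{structure}(b) to $R_u$
and the union of row $u$. For each resulting interval $I$, let
$q_I=\max_i|P'_u(Q_{u,i})\cap I|$. The set $Y_I$ covers all the points
counted here. Since the loop in step \ref{greedy} has stopped,
$q_I\le c(Y_I)/\pi_u$. As $c(R_u)\le J$, we get
$$\sum_Iq_I=O(\log^2m)\,J/\pi_u .$$
Use (\ref{conc}) with $q=q_I$ for each interval with $q_I\ge1$. For this
value of $q$, no term of $z_u$ is truncated. The intervals are disjoint,
they contain all the points needed by row $u$, and $R_u$ covers all their
points. Summing over the intervals gives
\begin{eqnarray*}
\lefteqn{\sum_i\left(|P'_u(Q_{0,i})|-|P_u(Q_{0,i})|\right)}\\
&\ge&\frac79\sum_i|P'_u(Q_{u,i})|-O(\log^3m)\frac J{\pi_u}.
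\end{eqnarray*}
If the event does not occur, this inequality fails by at most $Mm^3$.

Now remove the conditioning and take expectations. By symmetry, all the
entries of rows $0$ and $u$ have the same value $n'_u$ of $\Exp|P'_u|$, and
all the entries of row $0$ have the same value $n_u$ of $\Exp|P_u|$.
Dividing by $M$,
$$n_u\le{\textstyle\frac29}n'_u+O(\log^3m)\,\mu/\pi_u+m^{-7}.$$
The lemma follows, since $n'_u\le n_{u-1}$ and $\mu/\pi_u\ge m^{-3}/2$.
\end{proof}

\begin{lemma}\label{step}
For every $Q\in\QQ$, the set $H'\cup Z'(Q)$ satisfies the inequalities of
$(a,b-\epsilon a)$-feasibility for $Q$. Moreover, for $Q$ drawn from $\DD$,
\begin{eqnarray*}
\Exp\,c(Z'(Q))&\le&\Exp\,c(Z(Q))+O(\log^4m)\,\mu,\\
\Exp\,c(H')&\le&c(H)+O(\log m)\,(J+M\,\Exp\,c(Z(Q))).
\end{eqnarray*}
\end{lemma}

\begin{proof}
By Theorem \ref{structure}(b), the set $E$ covers every needed point. Since
$\mu\ge1/m$, we have $c(E)\le m^2\le\pi_U$, and so $P'_U(Q)$ is empty. Thus
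each point of $P(Q)$ is covered by a selected set or by some $R_u$. All
these sets, as well as $B$, are contained in $H'\cup Z'(Q)$. The first claim
now follows from Theorem \ref{structure}(a).

We have $\pi_0n_0\le\mu$, and Lemma \ref{decay} gives
$$\pi_un_u\le\pi_{u-1}n_{u-1}/2+O(\log^3m)\,\mu .$$
By induction, $\pi_un_u=O(\log^3m)\,\mu$ for all $u$. The sets selected at
price $\pi_u$ have expected cost at most
$\pi_un_{u-1}=2\pi_{u-1}n_{u-1}$. Summing over $u$ bounds the cost of $Z'$.
Finally, $H'$ adds to $H$ the $U$ sets $R_u$, each of cost at most $J$, and
fewer than $(U+1)M$ private sets of random scenarios.
\end{proof}

\begin{theorem}\label{twostage}
There is a $\beta=O(\log^9m)$, depending only on $m$, for which the following
holds. Let $1\le M\le m$ and $J\ge1$, and suppose that any $M$ scenarios of
$\QQ$ can be served together at cost at most $J$. Then there is a
distribution over edge sets $H$ such that, for every $Q\in\QQ$,
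$$\Exp\left[c(H)+M\cdot OPT(Q\mid H)\right]\le\beta J .$$
\end{theorem}

\begin{proof}
Fix a distribution $\DD$ on $\QQ$, and start with $H=Z(Q)=\emptyset$. We
proceed in phases. At the start of a phase with parameter $D$, every set $S$
that separates a request $(s,t,r)\in Q$ has $d_{H\cup Z(Q)}(S)\ge r-D$. This
holds initially with $D=m$.

In a phase, put $a=D/(4\ln m)$ and $b=D$. Then $H\cup Z(Q)$ is
$(a,b)$-feasible for $Q$. Perform steps, with fresh samples each time, until
$b\le D/4$. This takes $O(\log m)$ steps, and $b\ge a$ before each of them.
At the end,
$$d_{H\cup Z(Q)}(S)\ge r-D/4-a\ln m=r-D/2,$$
so the next phase may use $D/2$. After $O(\log m)$ phases we have $D<1$. Cut
values are integers, so $H\cup Z(Q)$ then serves $Q$.

There are $O(\log^2m)$ steps in all. By Lemma \ref{step}, we have
$\Exp\,c(Z(Q))=O(\log^6m)\,\mu$ throughout, and hence
$\Exp\,c(H)=O(\log^9m)\,J$ at the end. It follows that for every $\DD$, some
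fixed set $H$ satisfies
$$c(H)+M\,\Exp_{Q\sim\DD}\,OPT(Q\mid H)\le\beta J .$$
There are finitely many edge sets and finitely many scenarios, so von
Neumann's minimax theorem gives the required distribution.
\end{proof}

\section{Randomized algorithm for \\ network design}\label{sec:rand}

We now combine the fractional algorithm with Theorem \ref{twostage}. We use
Jain's theorem \cite{J01}: if $x\in[0,1]^E$ serves a set of requests, then
so does some edge set of cost at most $2\,c\cdot x$. Set
$$K=2^{\lceil\sqrt{\log m\log\log m}\rceil},\qquad
M=\lceil4\beta(L+1)K\rceil .$$
Since $m$ is large, $M\le m$.

We define algorithms $ALG_0,ALG_1,\ldots$. The algorithm $ALG_h$ is given a
cost vector, and a request sequence whose optimal cost is promised to be
less than $K^h$. Since costs are integers, $ALG_0$ only has to buy the edges
of cost zero.

For $h\ge1$, put $\alpha=K^h$ and $J=2(L+1)\alpha$. The algorithm $ALG_h$
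divides the sequence into {\em windows}. When a request arrives, it performs
the following.
\begin{enumerate}
\item Update the vector $x$ by the fractional algorithm of Section
\ref{sec:frac}.
\item If this is the first request, or if $c\cdot(x-x^0)>\alpha/M$, open a
new window that begins with this request:
\begin{enumerate}
\item Set $x^0\gets x$.
\item Let $\QQ$ be the family of all request sets that are served by some
$x'\in[0,1]^E$ with $x'\ge x^0$ and $c\cdot(x'-x^0)\le\alpha/M$.
\item Begin an {\em attempt}: draw a fresh set $H$ from the distribution of
Theorem \ref{twostage} for $\QQ$, $M$ and $J$, and buy it. Start a new copy
of $ALG_{h-1}$, for which the edges of $H$ have cost zero.
\end{enumerate}
\item Let $Q$ be the set of requests of the current window, including the
new one. While $OPT(Q\mid H)\ge K^{h-1}$, abandon the current attempt and
begin another.\label{retry}
\item Pass to the current copy of $ALG_{h-1}$ the requests of $Q$ that it has
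not yet seen, and buy the edges it buys.
\end{enumerate}
The fractional algorithm ignores all these purchases, so $x$ and the windows
are determined by the input of $ALG_h$ alone.

\begin{lemma}\label{rec}
There is a $\gamma=O(\log^{11}m)$ such that $ALG_h$ serves every sequence
that keeps its promise, at expected cost at most $2\gamma^{h+1}K^{h+1}$.
\end{lemma}

\begin{proof}
We first check that Theorem \ref{twostage} applies. Take $M$ scenarios of
$\QQ$, served by vectors $x'_1,\ldots,x'_M$ as in the definition. Their
coordinatewise maximum serves all of them. By Lemma \ref{frac}, its cost is
at most
$$c\cdot x^0+\sum_ic\cdot(x'_i-x^0)\le(L+1)\alpha .$$
By Jain's theorem, the $M$ scenarios can be served together at cost at most
$J$.

Lemma \ref{frac} also shows that there are at most $1+LM$ windows. Fix one of
them, and let $Q$ be the set of all its requests. The value of $x$ after the
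last of these requests shows that $Q\in\QQ$. Moreover, $Q$ does not depend on
the random choices of $ALG_h$. Each attempt therefore has
$$\Exp\,c(H)\le\beta J,\qquad
\Exp\,OPT(Q\mid H)\le\frac{\beta J}M\le\frac{K^{h-1}}2 .$$
By Markov's inequality, an attempt is abandoned with probability at most
$1/2$, whatever happened in the earlier attempts. So the loop in step
\ref{retry} ends with probability one, and the expected number of attempts in
the window is at most $2$.

Given the sets $H$, each copy of $ALG_{h-1}$ receives a fixed sequence that
keeps its promise. By induction, all the requests are served. Let $t_h$ be the
worst expected cost of $ALG_h$ over all cost vectors and admissible sequences.
Then $t_0=0$ and
$$t_h\le2(1+LM)(\beta J+t_{h-1})\le\gamma K(\gamma K^h+t_{h-1}),$$
for a suitable $\gamma=O(\beta L^2)$ with $\gamma\ge2$. It follows that
$$t_h\le K^{h+1}(\gamma^2+\cdots+\gamma^{h+1})\le2\gamma^{h+1}K^{h+1}.$$
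\end{proof}

\begin{theorem}\label{main}
For arbitrary nonnegative costs and arbitrary requirements, online survivable
network design has a randomized algorithm with competitive ratio
$2^{O(\sqrt{\log m\log\log m})}$.
\end{theorem}

\begin{proof}
We use doubling and cost normalization, as in \cite{AAG05}. As long as the
optimal cost is zero, the edges of cost zero suffice. Afterwards, let
$\Lambda$ be the least integer power of $2$ that is at least the optimal cost
of the requests seen so far.

Whenever $\Lambda$ changes, we start a new run. Discard the edges of cost more
than $\Lambda$, and give every other edge the cost
$\lceil mc_e/\Lambda\rceil\in\{0,\ldots,m\}$. As long as $\Lambda$ keeps its
value, the optimal cost in the new instance is at most $2m$. Let $h$ be the
least integer with $K^h>2m$, and run $ALG_h$ on the new instance, starting
from the first request of the sequence.

We have $K^h\le2mK$. By Lemma \ref{rec}, the expected cost of the run, measured
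in the original costs, is at most
$$\frac\Lambda m\cdot2\gamma^{h+1}K^{h+1}\le4\gamma^{h+1}K^2\Lambda .$$
The values of $\Lambda$ over all the runs sum to at most four times the final
optimal cost. Finally, $h=O(\sqrt{\log m/\log\log m})$ and
$\log\gamma=O(\log\log m)$. Hence
$\gamma^{h+1}K^2=2^{O(\sqrt{\log m\log\log m})}$.
\end{proof}

\section{Concluding Remarks}\label{sec:conclude}

\begin{itemize}
\item The polylogarithmic ratio asked for in \cite{DEHLS18,HS26} remains open.
Theorem \ref{twostage} loses only a polylogarithmic factor, but we pay such a
factor at every level of the recursion. A multi-stage version in which the
losses add up would settle the question.
\item The algorithm computes exact optima and an optimal strategy in an
exponentially large game. It would be interesting to obtain the same ratio in
polynomial time, or deterministically.
\item Sections \ref{sec:frac} and \ref{sec:rand} use little about graphs. They
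apply to any online covering problem with unit coefficients that has a
polylogarithmic integrality gap and satisfies the conclusion of Theorem
\ref{twostage}.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{AAABN06}
N.~Alon, B.~Awerbuch, Y.~Azar, N.~Buchbinder and J.~Naor.
A general approach to online network optimization problems.
{\em ACM Trans. Algorithms}, 2006.

\bibitem{AAG05}
N.~Alon, Y.~Azar and S.~Gutner.
Admission control to minimize rejections and online set cover with
repetitions. In {\em SPAA}, 2005.

\bibitem{BC97}
P.~Berman and C.~Coulston.
On-line algorithms for Steiner tree problems. In {\em STOC}, 1997.

\bibitem{CK08}
C.~Chekuri and N.~Korula.
Single-sink network design with vertex connectivity requirements.
In {\em FSTTCS}, 2008.

\bibitem{C77}
B.~V.~Cherkassky.
A solution of a problem on multicommodity flows in a network.
{\em Ekonomika i Matematicheskie Metody}, 1977.

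\bibitem{DEHLS18}
S.~Dehghani, S.~Ehsani, M.~Hajiaghayi, V.~Liaghat and S.~Seddighin.
Greedy algorithms for online survivable network design.
In {\em ICALP}, 2018.

\bibitem{DV94}
Y.~Dinitz and A.~Vainshtein.
The connectivity carcass of a vertex subset in a graph and its incremental
maintenance. In {\em STOC}, 1994.

\bibitem{FTT04}
G.~W.~Flake, R.~E.~Tarjan and K.~Tsioutsiouliklis.
Graph clustering and minimum cut trees. {\em Internet Math.}, 2004.

\bibitem{GHL26}
M.~Garg, F.~Hommelsheim and A.~Lindermayr.
Optimal online weighted connectivity augmentation. arXiv:2610.42046, 2026.

\bibitem{GS26}
M.~Garg and A.~Subramanian.
Online connectivity augmentation. arXiv:2606.18160, 2026.

\bibitem{GGPSTW94}
M.~X.~Goemans, A.~V.~Goldberg, S.~Plotkin, D.~B.~Shmoys, \'E.~Tardos and
D.~P.~Williamson.
Improved approximation algorithms for network design problems.
In {\em SODA}, 1994.

\bibitem{GH61}
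R.~E.~Gomory and T.~C.~Hu.
Multi-terminal network flows. {\em J. SIAM}, 1961.

\bibitem{GKR12}
A.~Gupta, R.~Krishnaswamy and R.~Ravi.
Online and stochastic survivable network design.
{\em SIAM J. Comput.}, 2012. Preliminary version in {\em STOC}, 2009.

\bibitem{GPRS04}
A.~Gupta, M.~P\'al, R.~Ravi and A.~Sinha.
Boosted sampling: approximation algorithms for stochastic optimization.
In {\em STOC}, 2004.

\bibitem{HS26}
M.~Hajiaghayi and S.~Seddighin.
Online survivable network design with arbitrarily small connectivity loss.
arXiv:2611.16521, 2026.

\bibitem{IW91}
M.~Imase and B.~M.~Waxman.
Dynamic Steiner tree problem. {\em SIAM J. Discrete Math.}, 1991.

\bibitem{J01}
K.~Jain.
A factor 2 approximation algorithm for the generalized Steiner network
problem. {\em Combinatorica}, 2001.

\bibitem{KMPS26}
T.~Kesselheim, M.~Molinaro, K.~Patton and S.~Singla.
Online algorithms via minimax and posterior matching.
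arXiv:2608.01616, 2026.

\bibitem{LP20}
J.~Li and D.~Panigrahi.
Deterministic min-cut in poly-logarithmic max-flows. In {\em FOCS}, 2020.

\bibitem{LMT26}
Y.~Long, S.~Mahabadi and J.~Tarnawski.
Online vertex connectivity augmentation. arXiv:2611.15669, 2026.

\bibitem{L76}
L.~Lov\'asz.
On some connectivity properties of Eulerian graphs.
{\em Acta Math. Acad. Sci. Hungar.}, 1976.

\bibitem{NUW22}
J.~Naor, S.~W.~Umboh and D.~P.~Williamson.
Tight bounds for online weighted tree augmentation.
{\em Algorithmica}, 2022.

\bibitem{N12}
Z.~Nutov.
Approximating minimum-cost connectivity problems via uncrossable bifamilies.
{\em ACM Trans. Algorithms}, 2012.

\bibitem{VC71}
V.~N.~Vapnik and A.~Ya.~Chervonenkis.
On the uniform convergence of relative frequencies of events to their
probabilities. {\em Theory Probab. Appl.}, 1971.

\end{thebibliography}

\end{document}
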